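\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathscr{L}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}

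\title[A converse theorem for Ruelle zeta functions]{Compactness of transfer operators and a converse theorem for Ruelle zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the real H\"older potentials on a mixing topological Markov shift whose transfer operator is compact on some local Banach space of functions. This happens if and only if the Ruelle zeta functions twisted by unitary representations are meromorphic in the plane, with Nevanlinna characteristic at most linear in the dimension of the representation. It is also equivalent to the existence of a holomorphic model of the potential in a Hilbert space. These potentials form a vector space, so the property at one temperature implies it at all complex temperatures. The space contains the super-continuous functions and the roof functions of $C^\infty$ hyperbolic flows. As an application, the joint zeta function of $k$ orbit equivalent smooth hyperbolic flows is meromorphic on $\C^k$.
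\end{abstract}

\maketitle

\section{Introduction}

Fix an irreducible $N\times N$ matrix $\A$ of zeros and ones. Let $\Sigma$ be the space of sequences $x=x_0x_1\cdots$ in $\{1,\dots,N\}$ with $\A(x_mx_{m+1})=1$ for all $m$, and let $\sigma$ be the shift on $\Sigma$. Let $\var_m(f)$ be the largest oscillation of $f:\Sigma\to\C$ on a cylinder of length $m$. The function $f$ is \emph{H\"older} if $\var_m(f)=O(\theta^m)$ for some $\theta\in(0,1)$, and \emph{super-continuous} if this holds for all $\theta\in(0,1)$. Its transfer operator and zeta function are
\[
(\LL_f\phi)(x)=\sum_{\sigma y=x}e^{f(y)}\phi(y),\qquad
\zeta_f(z)=\exp\sum_{n\ge1}\frac{z^n}{n}\sum_{\sigma^nx=x}e^{S_nf(x)},
\]
where $S_nf=\sum_{k<n}f\circ\sigma^k$.

A \emph{local space} is a Banach space, continuously embedded in $C(\Sigma)$, which contains a nowhere vanishing function and is stable under multiplication by the indicators $1_{[i]}$ of the sets $\{x_0=i\}$. We denote by $\K$ the set of H\"older functions $f$ for which $\LL_f$ is a compact operator on some local space. Our starting point is the following result.

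\begin{thm}[Nakagawa \cite{Na}, Haydn \cite{Ha}]\label{thm:A}
If $\A$ is aperiodic and $f$ is super-continuous, then $f\in\K$ and $1/\zeta_f$ is entire.
\end{thm}

Compactness and continuation of the zeta function to the plane also occur together for analytic expanding maps \cite{Ru76}, for lattice models described by nuclear or Schatten class contractions in infinite dimension \cite{Ma,HR}, and for $C^\infty$ expanding circle maps \cite{Ru90,Je21}. In each case both properties are derived from a regularity assumption. For a general H\"older function, $\zeta_f$ is meromorphic in a disc \cite{Po,Ha}, but it need not extend to the plane \cite{PP}. This paper asks for which potentials the transfer operator can be made compact, and whether the zeta function detects it.

We first describe $\K$. A \emph{holomorphic model} of $f$ consists of bounded open subsets $\Omega_1,\dots,\Omega_N$ of a complex Hilbert space, a continuous map $\pi$ on $\Sigma$ with $\pi(x)\in\Omega_{x_0}$, and, whenever $\A(ij)=1$,
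\begin{itemize}
\item a holomorphic map $\psi_{ij}$ from $\Omega_j$ into a compact subset of $\Omega_i$,
\item a bounded holomorphic function $F_{ij}$ on $\Omega_j$.
\end{itemize}
We require that $\pi(ix)=\psi_{ix_0}(\pi x)$, and that $f$ differ from the function $ix\mapsto F_{ix_0}(\pi x)$ by $u-u\circ\sigma$ for some continuous $u$.

\begin{theorem}\label{thm:structure}
For a H\"older function $f:\Sigma\to\C$, the following are equivalent:
\begin{itemize}
\item[(i)] $f\in\K$;
\item[(ii)] $\LL_f$ is compact on a local Hilbert space;
\item[(iii)] $f$ has a holomorphic model.
\end{itemize}
Moreover, $\K$ is a complex vector space.
\end{theorem}

We turn to zeta functions. A tuple $\rho\in U(d)^N$ is a unitary representation of the free group on the symbols. The corresponding twisted zeta function is
\[
\zeta_f(z,\rho)=\exp\sum_{n\ge1}\frac{z^n}{n}\sum_{\sigma^nx=x}e^{S_nf(x)}\tr(\rho_{x_0}\cdots\rho_{x_{n-1}}).
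\]
The next condition involves only the sums of $f$ over periodic orbits.
\begin{itemize}
\item[(M)] For every $R>0$ there is $C>0$ such that, for all $d$ and all $\rho\in U(d)^N$, the germ $\zeta_f(\cdot,\rho)$ is a quotient of two holomorphic functions on $\{|z|<R\}$ which equal $1$ at $0$ and are bounded by $e^{Cd}$.
\end{itemize}
By Nevanlinna's factorization theorem, (M) says that each $\zeta_f(\cdot,\rho)$ is meromorphic on $\C$, with characteristic at most $C(R)d$ at radius $R$. Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(i)] Every $f\in\K$ satisfies \textup{(M)}.
\item[(ii)] If $\A$ is aperiodic, then every real H\"older function satisfying \textup{(M)} belongs to $\K$.
\end{itemize}
\end{theorem}

Part (i) assumes no smoothness and no nuclearity. Indeed, the eigenvalues need not be summable and the trace formula may fail, even for super-continuous $f$ \cite{Je20,Na}. Part (ii) is a converse theorem in the spirit of Weil \cite{We}: the analytic behavior of the twists forces the existence of a compact operator. The uniformity in $d$ cannot be dropped. In Appendix \ref{app} we construct a real H\"older function outside $\K$ for which every $1/\zeta_f(\cdot,\rho)$ is a polynomial.

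\begin{corollary}\label{cor}
If $f_1,\dots,f_k\in\K$, then $(z,s)\mapsto\zeta_{s_1f_1+\dots+s_kf_k}(z,\rho)$ is meromorphic on $\C\times\C^k$ for every $\rho$. If $\A$ is aperiodic and two real H\"older functions $f,g$ satisfy \textup{(M)}, then so does $\alpha f+\beta g$ for all $\alpha,\beta\in\C$. If in addition $f>0$, then the zeta function $s\mapsto\zeta_{-sf}(1)$ of the suspension flow is meromorphic on $\C$.
\end{corollary}

Our last result shows that $\K$ contains the potentials arising from smooth hyperbolic flows. Let $\widehat\Sigma$ be the two-sided shift defined by $\A$.

\begin{theorem}\label{thm:flows}
\begin{itemize}
\item[(i)] Let $\Lambda$ be a compact hyperbolic set without fixed points of a $C^\infty$ flow $\varphi^t$. Let $\pi:\widehat\Sigma\to\Lambda$ and $r:\widehat\Sigma\to(0,\infty)$ be continuous, with $\pi(\sigma\omega)=\varphi^{r(\omega)}(\pi\omega)$. Then some $f\in\K$ has the same sums as $r$ over all periodic orbits.
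\item[(ii)] Consider $k$ flows of class $C^\infty$, restricted to basic sets without fixed points, with orbit equivalences from the first to the others. For a prime closed orbit $\gamma$ of the first, let $l_j(\gamma)$ be the period of the corresponding orbit of the $j$-th. Then
\[
\prod_\gamma\bigl(1-e^{-s_1l_1(\gamma)-\dots-s_kl_k(\gamma)}\bigr)^{-1}
\]
extends meromorphically to $\C^k$.
\end{itemize}
\end{theorem}

For $k=1$, part (ii) is Smale's conjecture, for which see \cite{GLP,DZ,DG}. For $k\ge2$ it applies, for instance, to the marked length spectra of any $k$ negatively curved metrics on a closed manifold. The orbit equivalences are then usually not differentiable.

We comment on the methods and their sources. For Theorem \ref{thm:main} (i) we use the determinant attached to a splitting of an operator into a small part and a finite-rank part, as in \cite{BT,Je21}. We extract the weight of a periodic orbit from tensor powers of the operators for $f$ and $-f$; a similar device appears in Wan's work on unit root zeta functions \cite{Wa}. For part (ii), we recover the Gibbs measure from the leading pole of a twisted zeta function, and then obtain a norm from a linear-quadratic control problem on a tree. The closest earlier work known to us is that of Augat, Martin and Shamovich \cite{AMS}. They show that a power series in one variable is meromorphic on $\C$ exactly when it has a compact operator realization, and that a non-commutative series is uniformly entire exactly when it has a compact quasinilpotent one. Theorem \ref{thm:flows} uses the anisotropic spaces of \cite{FRS} and the reduction of a flow to finitely many Poincar\'e maps, as in \cite{Fr,Je26}.

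Section \ref{sec:prelim} collects elementary facts. Section \ref{sec:hilbert} contains a construction of Hilbert spaces which serves all three theorems. The theorems are proved in Sections \ref{sec:structure}--\ref{sec:flows}.

\section{Preliminaries}\label{sec:prelim}

A \emph{word} is any finite string $w$ of symbols, possibly empty or inadmissible. We write $|w|$ for its length, $w|k$ for its first $k$ symbols, $\sigma^kw$ for the remaining ones, and $[w]$ for the set of points of $\Sigma$ beginning with $w$. For a tuple $Z$ of matrices, $Z^w=Z_{w_0}\cdots Z_{w_{|w|-1}}$ and $\|Z\|=\max_i\|Z_i\|$. The constant $C$ may change from line to line.

The \emph{branches} of $\LL_f$ are $T_i\phi=\LL_f(1_{[i]}\phi)$. For $|w|=n$ put $T_w=T_{w_{n-1}}\cdots T_{w_0}$. Then
\[
T_w\phi(x)=e_w(x)\phi(wx),\qquad e_w(x)=e^{S_nf(wx)},
\]
if $wx\in\Sigma$, and $T_w\phi(x)=0$ otherwise. On a local space, $\LL_f$ is compact if and only if all $T_i$ are.

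We often use the following remark. Let $J:E\to C(\Sigma)$ be bounded, and suppose $Jt_i=T_iJ$ for bounded operators $t_i$ on the Banach space $E$. Give $J(E)$ the quotient norm. If the $t_i$ are compact, then so are the $T_i$ on $J(E)$. If $E$ is a Hilbert space, then so is $J(E)$, and the essential norm of $T_i$ is at most that of $t_i$.

\begin{lemma}\label{lem:local}
Let $\B$ be a Banach space, continuously embedded in $C(\Sigma)$ and containing a nowhere vanishing function, on which the $T_i$ are compact. For $m\ge1$, the space $\B^{(m)}=\sum_{|v|=m}1_{[v]}\B$ is a local space on which the $T_i$ are compact. It is a Hilbert space if $\B$ is.
\end{lemma}
\begin{proof}
Apply the remark to the $\ell^2$-sum of $N^m$ copies of $\B$, using
$T_i\sum_v1_{[v]}\phi_v=\sum_v1_{[v]}T_i\phi_{(iv)|m}$.
\end{proof}

Suppose that the $T_i$ are compact on $\B\subset C(\Sigma)$. The unit ball of $\B$ is equicontinuous, because $\phi(ix)=e^{-f(ix)}T_i\phi(x)$. Since the embedding is injective, Ehrling's lemma gives $\|T_i\phi\|\le\epsilon\|\phi\|+C_\epsilon\|T_i\phi\|_\infty$ for each $\epsilon>0$. By iteration,
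\begin{equation}\label{eq:ehr}
\|T_w\phi\|\le\epsilon^n\|\phi\|+C_\epsilon\sum_{k=1}^n\epsilon^{n-k}\|T_{w|k}\phi\|_\infty,\qquad n=|w|.
\end{equation}

Replacing $f$ by $f+u-u\circ\sigma$, with $u$ continuous, conjugates the $T_i$ by $e^u$. As $\Sigma$ is totally disconnected, a nowhere vanishing continuous function has a continuous logarithm. We may therefore arrange that $1\in\B$, and we then call $(f,\B)$ \emph{normalized}. Periodic sums are unchanged, and so is the property $\sup_n\var_n(S_nf)<\infty$ of H\"older functions.

\begin{lemma}\label{lem:contract}
Let $(f,\B)$ be normalized. There are $C>0$ and $\theta\in(0,1)$ such that, for $wx\in\Sigma$ and $\phi\in\B$,
\[
\|T_w\phi\|\le C|e_w(x)|\,\|\phi\|,\qquad
\|T_w\phi-\phi(wx)T_w1\|\le C\theta^{|w|}|e_w(x)|\,\|\phi\|.
\]
\end{lemma}
\begin{proof}
Put $M_0=e^{\|f\|_\infty}$ and $n=|w|$. Then
\[
\|T_{w|k}\phi\|_\infty\le CM_0^{n-k}|e_w(x)|\sup_{[w|k]}|\phi|.
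\]
Inserting this in \eqref{eq:ehr} with $\epsilon=1/(2M_0)$ gives the first bound.

Let $\gamma_n$ be the supremum of $\|T_w\phi\|/|e_w(x)|$ over $|w|=n$, $wx\in\Sigma$ and $\|\phi\|\le1$ with $\phi(wx)=0$. For such $\phi$ we have $\sup_{[w|k]}|\phi|\le\var_k(\phi)$. The same computation and equicontinuity give $\gamma_n\to0$. If $w=w'w''$, then $T_{w'}\phi$ vanishes at $w''x$, so $\gamma_{n+m}\le\gamma_n\gamma_m$. Hence $\gamma_n$ decays exponentially. Apply this to $\phi-\phi(wx)$.
\end{proof}

\section{A construction of Hilbert spaces}\label{sec:hilbert}

The next proposition passes from arbitrarily small essential norms, attained on different spaces, to compactness on a single space.

\begin{proposition}\label{prop:glue}
Let $h\in C(\Sigma)$ vanish nowhere, and let $\V$ be the linear span of the functions $T_wh$. Suppose that for each $\epsilon>0$ there is a norm on $\V$ whose unit ball $K$ is uniformly bounded, and such that each $T_iK$ is covered by finitely many sets $e+\epsilon K$ with $e\in\V$. Then $\LL_f$ is compact on a local Hilbert space.
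\end{proposition}

The covering condition holds if the norm is induced by a Banach space on which the $T_i$ have essential norm at most $\epsilon/3$.

\begin{proof}
We may replace $K$ by its closure in $(\V,\|\cdot\|_\infty)$, since this preserves the covering condition. Let $\phi_n\in K$ tend to $0$ uniformly. If $T_i\phi_n\in e+\epsilon K$ for infinitely many $n$, then $-e\in\epsilon K$. Thus $\limsup\|T_i\phi_n\|\le2\epsilon$. It follows that $\|T_i\phi\|\le3\epsilon\|\phi\|+C\|\phi\|_\infty$ on $\V$.

Put $\delta_j=(4N)^{-j}$ for $j\ge1$. We obtain norms $\|\cdot\|_j\ge\|\cdot\|_\infty$, finite-dimensional spaces $E_j\subset\V$ and constants $C_j$ such that, for $\phi\in\V$,
\begin{gather}
T_i\phi=e+\delta_j\phi',\quad e\in E_j,\quad\|e\|_j\le C_j\|\phi\|_j,\quad\|\phi'\|_j\le\delta_j\|\phi\|_j,\label{eq:split}\\
\|T_i\phi\|_j\le\delta_j^2\|\phi\|_j+C_j\|\phi\|_\infty.\label{eq:LY}
\end{gather}
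Choose a sequence $(r_k)$ spanning $\V$, scaled so that $2^k\|r_k\|_j\to0$ for each $j$. Fix linear maps $s_j:(E_j,\|\cdot\|_j)\to\ell^2(\N)$ which express each $e\in E_j$ as a finite sum $\sum_ks_j(e)_kr_k$. Take $c_1\ge\sup_k2^k\|r_k\|_1$. For $j\ge2$, take $c_j\in(0,1]$ with $c_jC_j\|s_j\|\le1$.

Let $\mathcal I$ be the set of pairs $\alpha=(k,w)$, where $k\ge1$ and $w$ is a word. Write $\alpha i=(k,wi)$ and $\omega_\alpha=2^{-k}(2N)^{-|w|}$, so that $\sum\omega_\alpha^2<\infty$. We define $a_\alpha\in\V$ recursively, starting from $a_{(k,\emptyset)}=r_k$. Given $a_\alpha$, let $j(\alpha)$ be the largest $j\le k+|w|$ with $\|a_\alpha\|_j\le c_j\omega_\alpha$. Use \eqref{eq:split} with $j=j(\alpha)$ to write
\begin{equation}\label{eq:atoms}
T_ia_\alpha=e_{\alpha,i}+\delta_{j(\alpha)}a_{\alpha i}.
\end{equation}
By induction, $j(\alpha)$ exists and $j(\alpha i)\ge j(\alpha)$.

We claim that $\{\alpha:j(\alpha)\le j_0\}$ is finite for each $j_0$. It contains only finitely many $(k,\emptyset)$. If it were infinite, K\"onig's lemma would give an infinite branch on which $j(\alpha)$ is eventually a constant $j$. Let $a_n$ be the functions along this branch. Then $\|a_n\|_j=O(\delta_j^n)$. Since $E_j$ is finite-dimensional, \eqref{eq:split}--\eqref{eq:atoms} give
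\[
\|a_{n+1}\|_{j+1}\le(\delta_{j+1}^2/\delta_j)\|a_n\|_{j+1}+O(\delta_j^n).
\]
Thus $\|a_n\|_{j+1}=O(\delta_j^n)=o((2N)^{-n})$. This forces $j(\alpha)>j$ far along the branch, a contradiction.

Let $(\mathbf e_\alpha)$ be the standard basis of $\ell^2(\mathcal I)$, and set
\[
J\mathbf e_\alpha=a_\alpha,\qquad
t_i\mathbf e_\alpha=\delta_{j(\alpha)}\mathbf e_{\alpha i}+\sum_ks_{j(\alpha)}(e_{\alpha,i})_k\,\mathbf e_{(k,\emptyset)}.
\]
The map $J:\ell^2(\mathcal I)\to C(\Sigma)$ is bounded because $\|a_\alpha\|_\infty\le C\omega_\alpha$. The first part of $t_i$ is compact by the claim. The second is Hilbert--Schmidt, since its value at $\mathbf e_\alpha$ has norm $O(\omega_\alpha)$. By \eqref{eq:atoms}, $Jt_i=T_iJ$. The range of $J$ contains $h$, so Lemma \ref{lem:local} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

Proposition \ref{prop:glue} gives (i)$\Rightarrow$(ii).

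\emph{(ii)$\Rightarrow$(iii).} Let $(f,\B)$ be normalized, with $\B$ a Hilbert space. Choose $m$ with $\var_m(f)<1$. By Lemma \ref{lem:local} we may assume that $\B$ contains all $1_{[v]}$ with $|v|=m$. Let $\pi(x)=\ev_x\in\B^*$ be evaluation at $x$. This map is continuous by equicontinuity, and the compact sets $\pi([v])$, $|v|=m$, are disjoint. Take $r_0$ so small that their open $r_0$-neighborhoods are disjoint. Let $O_j$ be the $r_0$-neighborhood of $\pi([j])$.

For nonempty $w$ put $\psi_w(\nu)=T_w^*\nu/\nu(T_w1)$, and let $\psi_\emptyset$ be the identity. Suppose that $\nu=\ev_x+\eta$ with $\|\eta\|<r_0$, and that $wx\in\Sigma$. If $r_0$ is small, Lemma \ref{lem:contract} gives $|\nu(T_w1)/e_w(x)-1|\le1/2$. Also,
\[
(\psi_w\nu-\ev_{wx})(\phi)=\frac{\eta\bigl(T_w\phi-\phi(wx)T_w1\bigr)}{\nu(T_w1)},
\]
so that
\begin{equation}\label{eq:proj}
\|\psi_w\nu-\ev_{wx}\|\le C\theta^{|w|}\|\eta\|.
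\end{equation}
For $\nu\in O_j$ define
\[
\Delta(\nu)=\sup_{w:\,[wj]\ne\emptyset}\theta^{-|w|/2}\dist(\psi_w\nu,\pi(\Sigma)).
\]
By \eqref{eq:proj}, $\Delta$ is continuous and vanishes on $\pi(\Sigma)$. Put $\Omega_j=\{\nu\in O_j:\Delta(\nu)<r\}$ with $r>0$ small.

Let $\A(ij)=1$. By \eqref{eq:proj}, the closure of $\psi_i(\Omega_j)$ lies in $O_i$. It is compact because $T_i^*$ is compact. It lies in $\Omega_i$ because $\psi_w\psi_i=\psi_{wi}$ implies $\Delta(\psi_i\nu)\le\theta^{1/2}\Delta(\nu)$. We take $\psi_{ij}=\psi_i|_{\Omega_j}$. On the part of $\Omega_j$ near $\pi([v])$, fix $y\in[v]$ and put
\[
F_{ij}(\nu)=f(iy)+\Log\bigl(e^{-f(iy)}\nu(T_i1)\bigr),
\]
with the principal logarithm. This function is bounded and holomorphic, and $F_{ij}(\ev_x)=f(ix)$.

\emph{(iii)$\Rightarrow$(i).} We may assume $f(ix)=F_{ix_0}(\pi x)$. On $\bigoplus_jH^\infty(\Omega_j)$ define
\[
(t_i\Phi)_j=\A(ij)e^{F_{ij}}\,\Phi_i\circ\psi_{ij},\qquad J\Phi(x)=\Phi_{x_0}(\pi x).
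\]
By the Cauchy estimates, a bounded subset of $H^\infty(\Omega_i)$ is equicontinuous on compact sets. So $t_i$ is compact by the Arzel\`a--Ascoli theorem. Since $Jt_i=T_iJ$, the range of $J$ is the required local space.

Finally, the Cartesian product of models of $f$ and $g$ carries a model of $\alpha f+\beta g$. Hence $\K$ is a vector space. \qed

\section{Proofs of Theorem \ref{thm:main} (i) and Corollary \ref{cor}}\label{sec:direct}

Let $U=(U_1,\dots,U_N)$ be compact operators on a Hilbert space, and define $U_w$ in the same way as $T_w$. A function $t$ on nonempty words is a \emph{$\delta$-trace} of $U$ if $t(w)=\tr B_w$, where both $\rank B_w$ and $\delta^{-|w|}\|U_w-B_w\|$ are bounded by a polynomial in $|w|$. Two $\delta$-traces of $U$ differ by $O(|w|^C\delta^{|w|})$, because $|\tr B|\le\|B\|\rank B$.

\begin{lemma}\label{lem:det}
Let $t$ be a $\delta$-trace of $U$, and let $2N\delta R\le1$. There is $C$ such that, for all $d$ and $\rho\in U(d)^N$,
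\[
D_t(z,\rho)=\exp\Bigl(-\sum_{w\neq\emptyset}\frac{z^{|w|}}{|w|}t(w)\tr\rho^w\Bigr)
\]
extends holomorphically to $\{|z|<R\}$ and is bounded there by $e^{Cd}$.
\end{lemma}
\begin{proof}
Write $U_i=F_i+E_i$, with $F_i$ of finite rank and $\|E_i\|\le\delta$. Then $U_w-E_w$ has rank $O(|w|)$, so $t_0(w)=\tr(U_w-E_w)$ is a $\delta$-trace. Hence $\log(D_t/D_{t_0})$ is holomorphic and $O(d)$ on the disc.

Put $\mathbf F=\sum_iF_i\otimes\rho_i^{\mathsf T}$ and $\mathbf E=\sum_iE_i\otimes\rho_i^{\mathsf T}$. Then
\[
D_{t_0}=\exp\Bigl(-\sum_n\frac{z^n}n\tr\bigl((\mathbf F+\mathbf E)^n-\mathbf E^n\bigr)\Bigr)
=\det\bigl(I-z\mathbf F(I-z\mathbf E)^{-1}\bigr).
\]
The lemma follows from $\|z\mathbf E\|\le1/2$, $\|\mathbf F\|\le C$ and $\rank\mathbf F\le Cd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
By Theorem \ref{thm:structure}, both $f$ and $-f$ have compact branches on Hilbert spaces. Normalize them, and call the branches $T_i$ and $T_i'$. Let $\theta$ satisfy Lemma \ref{lem:contract} for both.

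For $|w|=n$ put $a(w)=e^{S_nf(w^\infty)}$ if $w^\infty=ww\cdots$ lies in $\Sigma$, and $a(w)=0$ otherwise. Take $M_0\ge1$ which bounds all $\|T_i\|$ and $\|T_i'\|$, and such that $M_0^{-n}\le|a(w)|\le M_0^n$ when $a(w)\neq0$. Given $R\ge1$, put $\delta=1/(2NR)$. Choose $k\ge2$ with $M_0\theta^k\le\delta$, and put $\epsilon=\theta^kM_0^{-2k-1}$. As in Lemma \ref{lem:det}, there are operators $B_w,B_w'$ of rank $O(n)$ within distance $\epsilon^n$ of $T_w,T_w'$. We claim that
\begin{equation}\label{eq:adams}
\tr(B_w^{k+1})\,\tr\bigl((B_w')^k\bigr)=a(w)+O(n^2\delta^n).
\end{equation}

For $l\in\{k,k+1\}$ we have $\|B_w^l-T_{w^l}\|=O(\epsilon^nM_0^{kn})$, and likewise for $B'_w$. If $a(w)=0$, then $T_{w^l}=T'_{w^l}=0$ and \eqref{eq:adams} follows. Otherwise, by Lemma \ref{lem:contract}, $T_{w^l}$ is within $C\theta^{ln}|a(w)|^l$ of the rank one operator $\phi\mapsto\phi(w^\infty)T_{w^l}1$, whose trace is $a(w)^l$. Therefore
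\[
\tr(B_w^{k+1})=a(w)^{k+1}\bigl(1+O(n\theta^{kn})\bigr).
\]
In the same way, $\tr((B_w')^k)=a(w)^{-k}(1+O(n\theta^{kn}))$. This proves \eqref{eq:adams}.

By Newton's identities, $\tr(B^l)$ is a polynomial with integer coefficients in the traces of the exterior powers of $B$. Separating positive and negative coefficients, we obtain
\[
\tr(B^{k+1})\,\tr\bigl((B')^k\bigr)=\tr\Phi^+(B,B')-\tr\Phi^-(B,B').
\]
Here each $\Phi^\pm$ is a finite direct sum of tensor products of exterior powers of its arguments, of total degree $2k+1$. The operators $U_i^\pm=\Phi^\pm(T_i,T_i')$ are compact, and $U_w^\pm=\Phi^\pm(T_w,T_w')$. The operator $\Phi^\pm(B_w,B_w')$ has rank $O(n^{2k+1})$, and its distance from $U_w^\pm$ is $O(\epsilon^nM_0^{2kn})=O(\delta^n)$. So $t^\pm(w)=\tr\Phi^\pm(B_w,B_w')$ is a $\delta$-trace of $U^\pm$.

By \eqref{eq:adams}, $\zeta_f(z,\rho)=e^{g(z)}D_{t^-}(z,\rho)/D_{t^+}(z,\rho)$, where $g$ is holomorphic and $O(d)$ on $\{|z|<R\}$, and $g(0)=0$. Lemma \ref{lem:det} now gives (M).
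\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use Rothstein's theorem \cite{Ro}, \cite[Theorem 4.1]{JP}: a function holomorphic near $\{0\}\times\C^k$, which extends meromorphically to $z\in\C$ for each fixed $s\in\C^k$, extends meromorphically to $\C\times\C^k$. With Theorems \ref{thm:structure} and \ref{thm:main} (i), this gives the first assertion. The others follow once Theorem \ref{thm:main} (ii) is proved. The restriction to $z=1$ is legitimate because, for $f>0$, the defining series of $\zeta_{-sf}$ converges near $z=1$ when $\Re s$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (ii)}\label{sec:converse}

Let $\A$ be aperiodic, and let the real H\"older function $f$ satisfy (M). After adding a constant and a H\"older coboundary, we have $\LL_f1=1$ and $\LL_f^*\mu=\mu$ for a probability measure $\mu$ of full support \cite{PP}. Choose $\theta\in(0,1)$ such that $f$ lies in $F_\theta=\{\phi:\var_m(\phi)=O(\theta^m)\}$. On this space, $1$ is a simple isolated eigenvalue of $\LL_f$.

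For a tuple $Z$ of $d\times d$ matrices with $\|Z\|<1$, put
\[
\D(Z)=\exp\Bigl(-\sum_{n\ge1}\frac1n\sum_{\sigma^nx=x}e^{S_nf(x)}\tr Z^{x|n}\Bigr).
\]
For any $Z$, let $\LL_Z\Phi=\sum_i(T_i\Phi)Z_i$ act on row vectors $\Phi\in F_\theta^d$. We need the following special case of Ruelle's theorem on H\"older weights.

\begin{thm}[\cite{Ru90}]\label{thm:B}
The germ $y\mapsto\D(yZ)$ extends holomorphically to $\{\theta\|Z\||y|<1\}$. Its zeros there are the reciprocals of the eigenvalues of $\LL_Z$ of modulus greater than $\theta\|Z\|$, with the same multiplicities.
\end{thm}

By Hartogs' theorem on series of homogeneous polynomials, $\D$ is therefore holomorphic on $\{\|Z\|<1/\theta\}$.

We measure the size of a matrix $M$ by
\[
\ell(M)=\log\det(I+M^*M)=\log\sum|\text{minors of }M|^2,
\]
where the empty minor equals $1$. The function $\ell$ is nonnegative and plurisubharmonic. For an $m\times m$ matrix, $\ell(\lambda M)\le\ell(M)+2m\log^+|\lambda|$. Let $J_m$ be the nilpotent Jordan block of size $m$. For a power series $Y(z)=\sum Y_jz^j$, put $Y(J_m)=\sum Y_j\otimes J_m^j$. The next lemma is a form of Szeg\H{o}'s limit theorem.

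\begin{lemma}\label{lem:szego}
If the matrix function $Y$ is holomorphic near the closed unit disc, then
\[
\sup_m\frac{\ell(Y(J_m))}m=\lim_{m\to\infty}\frac{\ell(Y(J_m))}m=\int_0^1\ell\bigl(Y(e^{2\pi is})\bigr)\,ds.
\]
\end{lemma}
\begin{proof}
The matrix $Y(J_{m+n})$ is block triangular with diagonal blocks $Y(J_m)$ and $Y(J_n)$. The formula with minors shows that $\ell(Y(J_m))$ is superadditive, which gives the first equality. If $Y$ is a polynomial, replacing $J_m$ by the cyclic shift is a perturbation of bounded rank and norm, so it changes $\ell$ by $O(1)$. The cyclic shift produces a Riemann sum for the integral. The general case follows by uniform approximation.
\end{proof}

\subsection{From zeta functions to the Gibbs measure}

Call a tuple $X$ \emph{nilpotent} if $X^w=0$ for all long words. Put $G(w)=\mu([w])=\int T_w1\,d\mu$, and $G(X)=\sum_wG(w)X^w$ for nilpotent $X$.

\begin{lemma}\label{lem:gibbs}
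For every $R\ge1$ there is $C$ such that $\ell(G(RX))\le Ck$ for all $k$ and all nilpotent tuples $X$ of $k\times k$ matrices with $\|X\|\le1$.
\end{lemma}
\begin{proof}
All constants below are independent of the matrices and their sizes.

\emph{Step 1.} Let $R'>0$ and $\rho\in U(d)^N$. By (M), $\D(yR'\rho)=u(y)/v(y)$, where $v(0)=1$ and $|u|,|v|\le e^{Cd}$ on the unit disc. Then $\|u(J_n)\|,\|v(J_n)\|\le e^{Cd}$ and $\det v(J_n)=1$. Hence
\[
\ell\bigl((u/v)(J_n)\bigr)=\log\det\bigl(u(J_n)^*u(J_n)+v(J_n)^*v(J_n)\bigr)\le Cnd.
\]
The left side is a plurisubharmonic function of $\rho$, since the Taylor coefficients of $\D(yR'\rho)$ are polynomials in $\rho$. Applying the maximum principle to one singular value at a time, we see that its maximum over tuples of contractions is attained at unitaries. Thus
\begin{equation}\label{eq:ray}
\ell\bigl(\D(yZ)|_{y=J_n}\bigr)\le C(R')nd\qquad\text{whenever }\|Z\|\le R'.
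\end{equation}

\emph{Step 2.} Fix $\eta\in U(k)$, and put
\[
Z_i(z,t)=\begin{pmatrix}zX_i&tI\\ t\eta&(1-t^2)I\end{pmatrix},\qquad g(y,z,t)=\D(yZ(z,t)).
\]
Choose $\kappa\in(0,1)$ with $(1+\kappa)(1+2\kappa)<1/\theta$, and put $r=1+\kappa$. Then $g$ is holomorphic near $\{|y|\le r,\ |z|\le1,\ |t|\le\kappa\}$. Let $c\ne0$ be the value at $y=1$ of $1/((1-y)\zeta_f(y))$. We claim that
\begin{equation}\label{eq:residue}
\lim_{t\to0}t^{-2k}g(1,z,t)=c^kp(z),\qquad p(z)=\det\bigl(I-\eta G(zX)\bigr).
\end{equation}

Write $\LL_{Z(z,t)}=L_0+tL_1+t^2L_2$. The operator $L_0$ is the direct sum of the nilpotent operator $z\LL_X$ and $k$ copies of $\LL_f$. Its eigenvalue $1$ is isolated and semisimple. The eigenvectors are the constants $(0,\xi)$, $\xi\in\C^k$, and the spectral projection $\Pi$ integrates the second component against $\mu$. We have $L_1(0,\xi)=(\xi\eta,0)$, so $\Pi L_1\Pi=0$. Moreover, $\Pi L_2(0,\xi)=(0,-\xi)$ and
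\[
\Pi L_1(I-L_0)^{-1}L_1(0,\xi)=\Pi L_1\Bigl(\sum_wz^{|w|}(T_w1)\xi\eta X^w,\,0\Bigr)=(0,\xi\eta G(zX)).
\]
By second order perturbation theory, the $k$ eigenvalues near $1$ are those of a matrix $W(t)=I+t^2(\eta G(zX)-I)+O(t^3)$. By Theorem \ref{thm:B}, $g(y,z,t)/\det(I-yW(t))$ is holomorphic in $y$ on a fixed disc around $1$ when $t$ is small. By Cauchy's formula it is continuous in $t$. Its value at $y=1$, $t=0$ is $c^k$, because $g(y,z,0)=\zeta_f(y)^{-k}$. This proves \eqref{eq:residue}.

\emph{Step 3.} Let $|t|=\kappa$. The matrix $g(rJ_n,z,t)$ is a polynomial in $z$. By \eqref{eq:ray}, $\ell(g(rJ_n,z,t))\le Cnk$ for $|z|=2R$. Lemma \ref{lem:szego} in the variable $z$ gives
\[
\ell\bigl(g(rJ_n\otimes I,\,I\otimes2RJ_m,\,t)\bigr)\le Cnmk.
\]
Divide by $n$, let $n\to\infty$, and use Lemma \ref{lem:szego} in the variable $y$. The mean of $\ell(g(y,2RJ_m,t))$ over $|y|=r$ is then at most $Cmk$. This function of $y$ is nonnegative and subharmonic, so $\ell(g(1,2RJ_m,t))\le Cmk$.

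By \eqref{eq:residue}, the $m\times m$ matrix $c^{-k}t^{-2k}g(1,2RJ_m,t)$ is holomorphic for $|t|\le\kappa$ and equals $p(2RJ_m)$ at $t=0$. The maximum principle gives $\ell(p(2RJ_m))\le Cmk$. By Lemma \ref{lem:szego} again, the mean of $\log(1+|p|^2)$ over $|z|=2R$ is at most $Ck$. Hence $\log|p(R)|\le Ck$.

Finally, choose $\eta$ so that $-\eta G(RX)$ is positive semidefinite. Then $p(R)=\prod_j(1+s_j)$, where the $s_j$ are the singular values of $G(RX)$. Thus $\ell(G(RX))\le2\log p(R)\le Ck$.
\end{proof}

We need the same bound with arbitrary prefixes and suffixes.

\begin{lemma}\label{lem:hair}
For every $R\ge1$ there are $\Theta\ge1$ and $C$ with the following property. Let $X$ be as in Lemma \ref{lem:gibbs}, and let $m\ge0$. Let $M$ be the matrix with rows $(a,u)$ and columns $(b,v)$, where $1\le a,b\le k$ and $|u|,|v|\le m$, and with entries
\[
\Theta^{-|u|-|v|}\sum_wG(uwv)R^{|w|}(X^w)_{ab}.
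\]
Then $\ell(M)\le Ck$.
\end{lemma}
\begin{proof}
Fix a minor of $M$. Let $s$ be the total length of the words in its row and column indices. Regard $X$ as a weighted directed graph on $k$ vertices with labelled edges. For each selected row $(a,u)$, attach a path with $|u|$ new vertices which spells $u$ and ends at $a$. For each selected column $(b,v)$, attach a path with $|v|$ new vertices which starts at $b$ and spells $v$. The edges meeting $a$ and $b$ receive the weights $(2N)^{-|u|}$ and $(2N)^{-|v|}$. All other new edges receive weight $1$.

The resulting tuple $X'$ is nilpotent and has size $k+s$. Since $\sum_{u\ne\emptyset}(2N)^{-2|u|}\le1$, we have $\|X'\|\le3$. Consider the minor of $G(RX')$ indexed by the initial vertices of the first paths and the final vertices of the second. It equals $(R\Theta/2N)^s$ times the given minor. By Lemma \ref{lem:gibbs}, its modulus is at most $e^{C_0(k+s)}$, with $C_0\geq0$ depending only on $R$.

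Take $\Theta=4N^2e^{C_0}$. The given minor is then at most $e^{C_0k}(2N)^{-s}$ in modulus. Summing over all sets of rows and columns gives
\[
e^{\ell(M)}\le e^{2C_0k}\prod_u\bigl(1+(2N)^{-2|u|}\bigr)^{2k}\le e^{(2C_0+4)k}.\qedhere
\]
\end{proof}

\subsection{A control problem on a tree}

Let $\PP$ be the free algebra on the symbols, that is, the linear span of the words. Extend $G$ linearly to $\PP$. For nonnegative Hermitian forms $b$ and $q$, let $\Tr(b/q)$ be the supremum of $\sum_jb(p_j)$ over finite $q$-orthonormal families $(p_j)$.

\begin{lemma}\label{lem:forms}
For every $R\ge1$ there are nonnegative Hermitian forms $q,b$ on $\PP$ and constants $\Theta,C$ such that $b\le Cq$, $\Tr(b/q)\le C$, and
\[
q(R\,pi)\le q(p)+b(R\,pi),\qquad|G(pv)|^2\le\Theta^{2|v|}q(p)
\]
for all $p\in\PP$, all symbols $i$ and all words $v$.
\end{lemma}
\begin{proof}
Let $\Theta$ and $C_1$ be the constants of Lemma \ref{lem:hair} for the radius $eR$. By scaling $X$, they serve for all smaller radii as well.

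\emph{Step 1: the energy.} Fix $m$ and $n$. Let $\U\subset\PP$ be the Hilbert space with orthonormal basis $\Theta^{-|u|}u$, $|u|\le m$. For $p\in\PP$, let $Op$ be the vector $(\Theta^{-|v|}G(pv))_{|v|\le m}$, with the Euclidean norm.

Let $\Gamma$ be the free group on the symbols. Consider the directed graph with vertex set $\Gamma\times\{0,\dots,n\}$ and edges from $a=(\gamma,t)$ to $ai=(\gamma i,t+1)$. We call $t$ the \emph{layer} of $a$. Each connected component embeds in the Cayley tree of $\Gamma$, so the graph is a forest. The group $\Gamma$ acts on it on the left, simply transitively on each layer. Put $o_t=(1,t)$.

An \emph{input} is a square summable $\U$-valued function $x$ on the vertices. Its \emph{state}, \emph{output} and \emph{energy} are
\[
\xi_x(a)=\sum_{a'w=a}R^{|w|}x(a')w\in\PP,\quad(Mx)(a)=O\xi_x(a),\quad\E(x)=\|x\|^2+\|Mx\|^2.
\]
Put $Q_n=I+M^*M$. For a $\Gamma$-equivariant operator $W$, let $\tau(W)=\sum_t\tr W_{o_to_t}$ be its von Neumann trace.

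Replace $\Gamma$ by a finite quotient $\Gamma'$. Then $M$ becomes the transpose of a matrix as in Lemma \ref{lem:hair}, with $k=(n+1)|\Gamma'|$. Each minor of this matrix is a monomial in $R$, so $\ell$ is a convex function of $\log R$. Since $\Gamma$ is residually finite, there is a sequence of quotients along which the trace of each polynomial in $M^*M$, divided by $|\Gamma'|$, converges to its von Neumann trace. The norms stay bounded. Hence $\tau(\log Q_n)$ is nonnegative, convex in $\log R$, and at most $C_1(n+1)$ at all radii up to $eR$. With $\dot M=R\,\partial M/\partial R$, this gives
\begin{equation}\label{eq:entropy}
\tau(\log Q_n)\le C_1(n+1),\qquad2\Re\,\tau(Q_n^{-1}M^*\dot M)\le C_1(n+1).
\end{equation}

\emph{Step 2: the cost of a state.} Define
\[
q_t(p)=\min\{\E(x):\xi_x(o_t)=p\}.
\]
This is a positive definite form on the finite-dimensional space of states attainable at $o_t$, which contains $\U$. Clearly $\|Op\|^2\le q_t(p)$. Moving an input up by one layer and discarding the top layer does not increase its energy. So $q_{t+1}\le q_t$ on $\U$. We claim that
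\begin{equation}\label{eq:q0}
q_0(p)\le e^{C_1}\|p\|_\U^2,\qquad p\in\U.
\end{equation}

Let $Y_n$ be the Schur complement of $Q_n$ on layer $0$. Thus $\langle Y_nx_0,x_0\rangle$ is the least energy of an input equal to $x_0$ on that layer. Discarding the top layer shows that $Y_n\ge Y_{n-1}\ge I$. The compression of $Q_n$ to the layers $1,\dots,n$ is a copy of $Q_{n-1}$. By multiplicativity of the Fuglede--Kadison determinant $\exp\tau(\log|\cdot|)$ \cite{FK},
\[
\tau(\log Q_n)=\sum_{j=0}^n\tau(\log Y_j).
\]
The summands are nondecreasing and \eqref{eq:entropy} holds for every $n$. Hence $\tau(\log Y_n)\le C_1$.

Let $\iota p$ be the input with value $p$ at $o_0$ and zero elsewhere. For a unit vector $p\in\U$, Jensen's inequality and $\log Y_n\ge0$ give
\[
\langle Y_n^{-1}\iota p,\iota p\rangle\ge\exp\bigl(-\langle(\log Y_n)\iota p,\iota p\rangle\bigr)\ge e^{-C_1}.
\]
So $V=\iota^*Y_n^{-1}\iota\ge e^{-C_1}I$. For $p\in\U$, the function $x_0=Y_n^{-1}\iota V^{-1}p$ takes the value $p$ at $o_0$, and $\langle Y_nx_0,x_0\rangle=\langle V^{-1}p,p\rangle$. This proves \eqref{eq:q0}.

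\emph{Step 3: the cost beyond an edge.} Let $e$ be the edge from $a$ to $ai$. Its \emph{head side} is the component of $ai$ after $e$ is deleted. No directed path leaves the head side, and every path entering it uses $e$. The output on the head side is therefore $M^+x^++K_e\xi_x(a)$. Here $x^+$ and $M^+$ are the restrictions of $x$ and $M$ to the head side, and $K_ep$ takes the value $R^{1+|w|}O(piw)$ at $aiw$ and zero elsewhere. Put
\[
\beta_e(p)=\min_{x^+}\bigl(\|x^+\|^2+\|M^+x^++K_ep\|^2\bigr),\qquad
b_t(p)=\|Op\|^2+\sum_{e\text{ leaving }o_t}\beta_e(p).
\]
We claim that, for $1\le t\le n$ and $p\in\U$,
\begin{equation}\label{eq:riccati}
q_t(R\,pi)\le q_{t-1}(p)+b_t(R\,pi).
\end{equation}
Indeed, let $ai=o_t$, and delete the vertex $o_t$. On the component of $a$, use an input which is optimal for the state $p$ at $a$. On the head side of each edge leaving $o_t$, use the minimizer for $\beta_e(R\,pi)$. Use the input zero everywhere else. The state at $o_t$ is then $R\,pi$, and the energy is at most the right side of \eqref{eq:riccati}.

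\emph{Step 4: a trace bound.} Put $H_ex=K_e\xi_x(a)$. This finite-rank operator is the contribution to $M$ of the paths through $e$. A path of length $j$ has $j$ edges, so $\dot M=\sum_eH_e$ entrywise. By equivariance,
\[
\tau(Q_n^{-1}M^*\dot M)=\sum_t\ \sum_{e\text{ leaving }o_t}\tr(Q_n^{-1}M^*H_e).
\]
For an $\E$-orthonormal basis $(x_j)$ of the inputs, we claim that
\begin{equation}\label{eq:edge}
\tr(Q_n^{-1}M^*H_e)=\sum_j\langle H_ex_j,Mx_j\rangle=\sum_j\beta_e(\xi_{x_j}(a)).
\end{equation}
The first equality computes the trace in the inner product $\E$. Neither sum depends on the basis. We may thus assume that each basis vector $x$ is either supported on the head side or $\E$-orthogonal to all such inputs. In the first case both terms vanish. In the second, put $p=\xi_x(a)$ and $y^+=M^+x^++K_ep$. Then $x^+=-(M^+)^*y^+$ is the minimizer for $\beta_e(p)$, and
\[
\langle H_ex,Mx\rangle=\langle y^+-M^+x^+,y^+\rangle=\|y^+\|^2+\|x^+\|^2=\beta_e(p).
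\]
This proves \eqref{eq:edge}. We also have
\[
\sum_t\sum_j\|O\xi_{x_j}(o_t)\|^2=\tau(MQ_n^{-1}M^*)=\tau(I-Q_n^{-1})\le\tau(\log Q_n).
\]
The optimal inputs for a $q_t$-orthonormal family of states are $\E$-orthonormal. Therefore \eqref{eq:entropy} yields
\begin{equation}\label{eq:tracesum}
\sum_{t=0}^n\Tr(b_t/q_t)\le2C_1(n+1).
\end{equation}

\emph{Step 5: the limit.} Take $m=n\geq1$. The forms $q_t$ decrease with $t$. By \eqref{eq:q0} and \eqref{eq:tracesum}, the average over $t\in\{1,\dots,n\}$ of
\[
\Tr(b_t/q_t)+n\sum_{|u|\le n}(2N\Theta^2)^{-|u|}(q_{t-1}-q_t)(u)
\]
is at most $C=4C_1+2e^{C_1}$. Choose $t=t(n)$ for which this quantity is at most $C$. Then $b_t\le Cq_t$. Moreover, $(q_{t-1}-q_t)(p)\to0$ as $n\to\infty$ for each $p\in\PP$, since the form is nonnegative and this holds for words.

By \eqref{eq:q0}, along a subsequence, $q_{t(n)}$ and $b_{t(n)}$ converge pointwise on $\PP$ to forms $q$ and $b$. The trace bound involves only finite Gram matrices, so it passes to the limit. So do \eqref{eq:riccati} and $\|Op\|^2\le q_t(p)$.
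\end{proof}

\subsection{End of the proof}

Put $M_0=e^{\|f\|_\infty}$, fix $R\ge4M_0$, and take $q,b$ from Lemma \ref{lem:forms}. Let $H$ be the Hausdorff completion of $(\PP,q)$. Then $b=\|W\cdot\|^2$ for a Hilbert--Schmidt operator $W$ on $H$. Each functional $p\mapsto G(pv)$ extends to a bounded functional $\gamma_v$ on $H$.

Let $\mathcal G_i\subset H\times H$ be the closure of $\{(p,R\,pi):p\in\PP\}$. For $(x,y)\in\mathcal G_i$,
\[
\|y\|^2\le\|x\|^2+\|Wy\|^2,\qquad\gamma_v(y)=R\gamma_{iv}(x).
\]
Since $W$ is compact, the inequality shows that the first projection $\mathcal G_i\to H$ is bounded below on a closed subspace of finite codimension. Its range is thus closed, and it is also dense. Hence it has a bounded right inverse, which we write as $x\mapsto(x,R\,t_ix)$. If unit vectors $x_n$ tend weakly to $0$, then $Wt_ix_n\to0$, so $\limsup\|t_ix_n\|\le1/R$. Thus $t_i$ has essential norm at most $1/R$, and $\gamma_v\circ t_i=\gamma_{iv}$.

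The subspace $H_0=\bigcap_v\ker\gamma_v$ is invariant under the $t_i$. Let $\V$ be the span of the functions $T_u1$, and let $p\mapsto\phi_p$ be the linear map $\PP\to\V$ with $\phi_u=T_u1$. Then
\[
\gamma_v(p)=\int T_v\phi_p\,d\mu=\int_{[v]}\phi_p\,d\mu.
\]
Since $\mu$ has full support, $p$ vanishes in $H/H_0$ if and only if $\phi_p=0$. So $\V$ is a dense subspace of $H/H_0$, and $t_i$ induces $T_i$ on it.

It remains to show that the norm of $H/H_0$ dominates the supremum norm on $\V$. Put $\epsilon=2/R$. Write $T_i=F_i+E_i$, where $\|E_i\|\le\epsilon$ and $F_i$ is a bounded finite-rank operator with range in $\V$. Let $\phi\in\V$, and let $v$ be an admissible word of length $n$. Then
\[
T_v\phi=E_v\phi+\sum_{j=1}^nT_{\sigma^jv}\,\phi_j,\qquad\phi_j=F_{v_{j-1}}E_{v|(j-1)}\phi.
\]
The $\phi_j$ lie in a fixed finite-dimensional subspace of $\V$, so $\|\phi_j\|_\infty\le C\epsilon^j\|\phi\|$. Also, $\mu([\sigma^jv])\le CM_0^j\mu([v])$ for $j\le n$. Applying $\gamma_\emptyset$, we obtain
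\[
\Bigl|\int_{[v]}\phi\,d\mu\Bigr|\le C\|\phi\|\sum_{j=1}^n\epsilon^j\mu([\sigma^jv])\le C\|\phi\|\,\mu([v]).
\]
Hence $\|\phi\|_\infty\le C\|\phi\|$. Since $R$ is arbitrarily large, Proposition \ref{prop:glue} applies with $h=1$. Thus $f\in\K$. \qed

\section{Proof of Theorem \ref{thm:flows}}\label{sec:flows}

\begin{proof}[Proof of (i)]
\emph{Step 1: local maps.} We may pass to a presentation of $\widehat\Sigma$ by long central blocks. Indeed, each original branch $T_i$ is a sum of branches of the block presentation, so compactness is inherited.

Choose an adapted metric on the stable and unstable bundles. For each new symbol $i$, choose a point $\omega$ in its cylinder and a small transversal at $\pi\omega$. Parametrize it by the exponential map, using orthonormal coordinates $(a,b)$ in the stable and unstable spaces. If $\A(ij)=1$, the flow defines a Poincar\'e map $P_{ij}$ between the transversals, with a smooth passage time $r_{ij}$ close to $r(\omega)$. These maps have uniform $C^2$ bounds on a ball of fixed radius.

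Take the blocks long and then dilate the coordinates. The maps $P_{ij}$ become as $C^1$-close as we wish, on a large ball, to block diagonal linear maps which contract $a$ and expand $b$. These linear maps range over a fixed compact set, and we fix $\lambda<1$ strictly larger than their contraction rates and inverse expansion rates. Using a cutoff, extend $P_{ij}$ to a global diffeomorphism which is $C^1$-close to the linear map and equal to it outside a compact set. Extend $r_{ij}$ with compact support. A point $\omega$ of period $n$ gives a periodic orbit of the corresponding sequence of maps. This orbit stays near the origin, and its total passage time is $S_nr(\omega)$.

For $x\in\Sigma$, consider the points with bounded orbit under $P_{x_0x_1},P_{x_1x_2},\dots$. By the Hadamard--Perron theorem they form a graph $b=g_x(a)$. The functions $g_x$ are small in $C^1$, and in every $C^k$ norm they are bounded and depend H\"older continuously on $x$. Write
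\[
P_{x_0x_1}(a,g_x(a))=\bigl(q_x(a),g_{\sigma x}(q_x(a))\bigr).
\]
Then $q_x$ is a $\lambda$-contraction and $q_x(0)$ is small. All derivatives of positive order of $q_x^n=q_{\sigma^{n-1}x}\circ\dots\circ q_x$ decay exponentially in $n$.

\emph{Step 2: equivariant measures.} Let $\delta_x$ be the distribution $\delta(b-g_x(a))$. Then $\delta_{\sigma x}\circ P_{x_0x_1}=e^{-j_x(a)}\delta_x$, where $j_x$ is the logarithm of a transversal Jacobian. For $\beta\in\{0,1\}$ put
\begin{gather*}
v_x(a)=\beta r_{x_0x_1}(a,g_x(a))-j_x(a),\qquad
u_x(a)=\sum_{n\ge0}\bigl(v_{\sigma^nx}(q_x^n(a))-v_{\sigma^nx}(q_x^n(0))\bigr),\\
f_\beta(x)=v_x(0)+u_{\sigma x}(q_x(0)).
\end{gather*}
On bounded sets, the $u_x$ are bounded and H\"older in $x$ in every $C^k$ norm. So $f_\beta$ is H\"older, and
\begin{equation}\label{eq:cohom}
v_x+u_{\sigma x}\circ q_x=u_x+f_\beta(x).
\end{equation}
Summing \eqref{eq:cohom} along the periodic orbits of Step 1 shows that $f_1-f_0$ has the same periodic sums as $r$. As $\K$ is a vector space, it suffices to prove $f_\beta\in\K$.

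Take a smooth compactly supported $\chi\ge0$ which equals $1$ on $\{|a|,|b|\le1\}$. Choose its support so close to this set that $|q_x(a)|\le1$ on it. Define
\[
m_x=\chi e^{u_x}\delta_x,\qquad K_{ij}m=\chi e^{\beta r_{ij}}\,(m\circ P_{ij}).
\]
By \eqref{eq:cohom},
\begin{equation}\label{eq:equiv}
K_{ix_0}m_x=e^{f_\beta(ix)}m_{ix},\qquad ix\in\Sigma.
\end{equation}

\emph{Step 3: anisotropic spaces.} For a frequency $\xi=(\xi_a,\xi_b)$ put $\varrho=|\xi_b|/|\xi_a|$. Fix a small $c>0$. Let $o(\xi)$ be a smooth function of $\varrho$ which equals $1$ for $\varrho\le c$, equals $-1$ for $\varrho\ge1/c$, and decreases strictly in between. We also require $|o|\ge1/2$ outside $[2c,1/(2c)]$. For $s>0$, let $W_s$ be smooth and positive, with $W_s(\xi)=|\xi|^{s\,o(\xi)}$ for $|\xi|\ge1$. Let $H_s$ be the Hilbert space of distributions $m$ with $W_s\widehat m\in L^2$.

Write $\xi'=(DP_{ij})^{\mathsf T}\xi$. If $c$ is small and the $P_{ij}$ are close enough to linear, then the following hold.
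\begin{itemize}
\item The map $\xi\mapsto\xi'$ preserves the cone $\varrho\ge1/c$, and multiplies $\varrho$ by at least $1/\lambda$ when $c\le\varrho\le1/c$.
\item $|\xi'|\le\lambda|\xi|$ when $\varrho\le2c$, and $|\xi'|\ge|\xi|/\lambda$ when $\varrho\ge1/(2c)$.
\end{itemize}
So $o(\xi')\le o(\xi)$, with a uniform gap for $2c\le\varrho\le1/(2c)$. Consequently
\[
\limsup_{|\xi|\to\infty}W_s(\xi')/W_s(\xi)\le\lambda^{s/2}.
\]
We now argue as in \cite[Theorem 1]{FRS}, with the variable order calculus of \cite[Appendix A]{FRS}. By Egorov's theorem, $W_s(D)K_{ij}W_s(D)^{-1}$ is the product of the composition with $P_{ij}$ and a pseudodifferential operator of order zero with principal symbol $\chi e^{\beta r_{ij}}W_s(\xi')/W_s(\xi)$. The essential norm of the latter on $L^2$ is at most the upper limit of the modulus of its symbol. So $K_{ij}$ is bounded on $H_s$, with essential norm at most $C\lambda^{s/2}$, where $C$ is independent of $s$.

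The functions $\widehat m_x$ are uniformly bounded. By nonstationary phase they decay rapidly on $\{\varrho\le1/c\}$, uniformly in $x$, because $Dg_x$ is small. Thus, for large $s$, the map $x\mapsto m_x$ is bounded in $H_s$. It is continuous in the sense of distributions, hence weakly continuous. Define
\[
J:(H_s^*)^N\to C(\Sigma),\qquad J\Phi(x)=\Phi_{x_0}(m_x),\qquad(t_i\Phi)_j=\A(ij)K_{ij}^*\Phi_i.
\]
By \eqref{eq:equiv}, $Jt_i=T_iJ$ for the branches of $f_\beta$. So the $T_i$ have essential norm $O(\lambda^{s/2})$ on the range of $J$. For every large $s$, this range contains the same positive function $h(x)=\langle m_x,\chi\rangle$. Proposition \ref{prop:glue} gives $f_\beta\in\K$.
\end{proof}

\begin{proof}[Proof of (ii)]
We use the Bowen--Manning counting formula \cite[\S5]{Bo}; see also \cite[\S4.3]{Je26}. It provides finitely many suspension flows over topological Markov shifts, each with a time preserving semiconjugacy into the first basic set and a sign $\epsilon_\nu=\pm1$. For each prime closed orbit $\gamma$,
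\[
1-X=\prod_\nu\prod_{\gamma'}\bigl(1-X^{\deg\gamma'}\bigr)^{\epsilon_\nu}.
\]
Here $\gamma'$ runs over the prime closed orbits of the $\nu$-th suspension which cover $\gamma$, and $\deg\gamma'$ is the degree of the covering. Passing to irreducible components, we may assume that each shift is irreducible.

An orbit equivalence between flows without fixed points reparametrizes time continuously. Composing the $\nu$-th coding with the $j$-th equivalence therefore gives data as in (i). We obtain $f_{\nu j}\in\K$ whose sum over $\gamma'$ is $l_j(\gamma)\deg\gamma'$. When all $\Re s_j$ are large, the product in (ii) equals
\[
\prod_\nu\zeta_{-s_1f_{\nu1}-\dots-s_kf_{\nu k}}(1)^{\epsilon_\nu},
\]
and the series defining these factors converge near $z=1$. Corollary \ref{cor} completes the proof.
\end{proof}

\appendix
\section{The uniformity in (M) is necessary}\label{app}

\begin{theorem}
On the full shift on three symbols there is a real H\"older function $f\notin\K$ such that $1/\zeta_f(z,\rho)$ is a polynomial in $z$ for every $d$ and every $\rho\in U(d)^3$.
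\end{theorem}
\begin{proof}
Consider the homogeneous non-commutative polynomial
\[
P_d(Z_1,Z_2)=\sum_{\pi}\operatorname{sgn}(\pi)\,Z_1Z_2^{\pi(1)}\cdots Z_1Z_2^{\pi(2d)},
\]
where $\pi$ runs over the permutations of $\{1,\dots,2d\}$. Its nonzero coefficients are $\pm1$. By the Amitsur--Levitzki theorem \cite{AL}, it vanishes on matrices of size at most $d$. Choose $d_1<d_2<\cdots$ such that the degrees $n_l$ of $P_{d_l}$ satisfy $n_{l+1}\ge4n_l$. Put
\[
P(Z)=\sum_l2^{-n_l}P_{d_l}(Z_1,Z_2)=\sum_wc(w)Z^w,
\]
where $w$ runs over the words in the symbols $1,2$. Let $f=\log(1+c(w))$ on $[3w3]$, and $f=0$ elsewhere. Then $\var_m(f)=O(2^{-m})$.

Let $Z=z\rho$ and $Y=Z_1+Z_2$. Cutting the periodic orbits at the symbol $3$ gives
\begin{align*}
\zeta_f(z,\rho)^{-1}&=\det\Bigl(I-Z_3\sum_w(1+c(w))Z^w\Bigr)\det(I-Y)\\
&=\det\bigl(I-Y-Z_3-Z_3P(Z)(I-Y)\bigr).
\end{align*}
This is a polynomial in $z$, since only finitely many $P_{d_l}(Z)$ are nonzero.

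Suppose that the $T_i$ are compact on a local space $\B$, and let $h\in\B$ vanish nowhere. Note that $T_i\phi(x)=\phi(ix)$ for $i=1,2$. By \eqref{eq:ehr}, the sequence $T_1^nh$ is bounded in $\B$, and hence relatively compact. It converges uniformly to a nonzero constant, so $1\in\B$. Thus $\phi=T_31-1$ belongs to $\B$. This function equals $c(w)$ on $[w3]$ and vanishes at sequences without the symbol $3$.

Take $n=n_l$, a word $w$ of length $n$ with $|c(w)|=2^{-n}$, and $m=\lfloor n/2\rfloor$. We have $\|T_{w|k}\phi\|_\infty\le2^{-n}$ for $k>n/4$, and $\|T_{w|k}\phi\|_\infty\le1$ for all $k$. By \eqref{eq:ehr} with $\epsilon=1/16$, the functions $2^nT_{w|m}\phi$ are bounded in $\B$ as $l\to\infty$. But such a function takes the value $\pm1$ at $(\sigma^mw)333\cdots$ and the value $0$ at $(\sigma^mw)111\cdots$. This contradicts the equicontinuity of the unit ball of $\B$.
\end{proof}

\end{document}
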